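\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Zb}{\overline{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Col}{\mathcal{C}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Area}{Area}

\begin{document}
\title{Large genus asymptotics of Weil-Petersson volumes of subvarieties}
\author{Claude}
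\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Mirzakhani's large genus limits for Weil-Petersson volume polynomials hold on every sequence of subvarieties of $\M_g$ of codimension $o(g)$, and on no other sequence. The reason is geometric: a Weil-Petersson random curve on any such subvariety converges locally to the hyperbolic plane. No recursion formula is available on a general subvariety, and we use Stokes' formula in its place. The method also gives local convergence for eigenfunctions of the Weil-Petersson Laplacian with eigenvalue $o(g)$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Weil-Petersson volumes of subvarieties}
Let $\M_g$ be the moduli space of smooth complex curves of genus $g$, which we also regard as closed hyperbolic surfaces. The Weil-Petersson form $\omega=\sum d\ell_i\wedge d\tau_i$ represents the class $2\pi^2\kappa_1$ on $\Mb_g$. By a \emph{subvariety} we mean an irreducible closed algebraic subvariety $Z\subset\M_g$ of positive dimension. It may be singular, and its degree is arbitrary.

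Let $\Zb$ be the closure of $Z$ in $\Mb_g$, and let $p_n:\Mb_{g,n}\to\Mb_g$ be the forgetful map. Define
\begin{equation}\label{VZ}
V_{Z,n}(L_1,\dots,L_n)=\int_{p_n^*[\Zb]}\exp\Big(2\pi^2\kappa_1+\frac12\sum_{i=1}^nL_i^2\psi_i\Big),
\end{equation}
and put $V_{Z,n}=V_{Z,n}(0,\dots,0)$ and $V_Z=V_{Z,0}$. The normalized intersection numbers of $Z$ are the coefficients in
$$V_{Z,n}(2L_1,\dots,2L_n)=\sum_{d_1,\dots,d_n}[\tau_{d_1}\cdots\tau_{d_n}]_Z\prod_{i=1}^n\frac{L_i^{2d_i}}{(2d_i+1)!}.$$
For $Z=\M_g$, \eqref{VZ} is Mirzakhani's volume polynomial $V_{g,n}(L_1,\dots,L_n)$ \cite{Mi07b}. For a class $\alpha$ on $\Mb_g$ we write
$$\langle\alpha\rangle_Z=\frac1{V_Z}\int_{\Zb}\alpha\,e^{2\pi^2\kappa_1}.$$
Finally, $\PP_Z$ denotes the probability measure on $Z$ proportional to $\omega^{\dim Z}$, and $\E_Z$ its expectation.

\subsection{Large genus asymptotics and random surfaces}
Mirzakhani \cite{Mi13} proved that, for fixed $n$ and $L_1,\dots,L_n$,
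\begin{equation}\label{Mir}
\frac{V_{g,n+1}}{2g\,V_{g,n}}\to4\pi^2,\qquad\frac{V_{g,n}(L_1,\dots,L_n)}{V_{g,n}}\to\prod_{i=1}^n\frac{\sinh(L_i/2)}{L_i/2}.
\end{equation}
Mirzakhani-Zograf \cite{MZ} refined her limits to complete expansions. These estimates are the basis of the theory of random hyperbolic surfaces. For example, a random surface in $\M_g$ has large injectivity radius at most of its points \cite{Mi13,Mo}.

Huang \cite{Hu} treated super Weil-Petersson volumes, where Norbury's class $\Theta_{g,n}$ of codimension $2g-2+n$ is inserted. The two limits then become $\pi/2$ and $\prod\frac{\sinh(L_i/4)}{L_i/4}$. The constants left open in \cite{MZ} and \cite{Hu} were recently determined by Wang et al.\ \cite{Wa}, Liu-Xu \cite{LX} and Huang-Liu-Xu \cite{HLX}, and the expansion in \cite{Wa} is uniform in $n$. For pure $\psi$ and $\Theta$ intersection numbers, see \cite{Ag,GNYZ,GYZ}.

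All these works concern special cycles, whose intersection numbers satisfy Virasoro or KdV recursions. The two different answers in \cite{Mi13} and \cite{Hu} raise the question of which cycles have the asymptotics \eqref{Mir}. We know of no earlier result on this question for arbitrary subvarieties.

\subsection{Main results}
We show that the answer depends only on the codimension.

\smallskip
\noindent\textbf{Notations.} The letter $C$ denotes a positive absolute constant, which may change from line to line. Subscripts, as in $C_L$, record any dependence on parameters. We write $\ell_\gamma$ for the length of a closed geodesic $\gamma$, and $N(L)=N(X,L)$ for the number of simple closed geodesics of length at most $L$ on $X$. Sums over geodesics run over simple closed geodesics. Limits are taken as $g\to\infty$, possibly along a subsequence.

\begin{theorem}\label{Universal}
For a sequence of subvarieties $Z=Z_g\subset\M_g$, the following are equivalent.
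\begin{itemize}
\item[(1).] $\codim Z=o(g)$.
\item[(2).] For every $n\geq1$, locally uniformly on $\mathbb C^n$,
$$\frac{V_{Z,n}(L_1,\dots,L_n)}{(8\pi^2g)^n\,V_Z}\to\prod_{i=1}^n\frac{\sinh(L_i/2)}{L_i/2}.$$
\end{itemize}
In particular, \textup{(1)} implies that for all fixed $n$ and $d_1,\dots,d_n$,
$$\frac{V_{Z,n+1}}{2g\,V_{Z,n}}\to4\pi^2,\qquad\frac{[\tau_{d_1}\cdots\tau_{d_n}]_Z}{V_{Z,n}}\to1.$$
\end{theorem}

The implication (2)$\Rightarrow$(1) is elementary. The other implication comes from the following asymptotics of $\kappa$ classes. Define $s_0=1$, $s_1=\frac3{4\pi^2},\dots$ by
\begin{equation}\label{sa}
\sum_{a\geq0}s_a\frac{u^{a+1}}{(a+1)!}=4\pi^2\,\frac{\sin\sqrt{\pi^2-u/2}}{\sqrt{\pi^2-u/2}}.
\end{equation}

\begin{theorem}\label{Kappa}
Let $\codim Z=o(g)$ and $d=\dim Z$. Then, for any fixed $a_1,\dots,a_m\geq0$,
$$\frac{\langle\kappa_{a_1}\cdots\kappa_{a_m}\rangle_Z}{(2g)^m}\to s_{a_1}\cdots s_{a_m},\qquad\frac{\int_{\Zb}\lambda_1\kappa_1^{d-1}}{\int_{\Zb}\kappa_1^d}\to\frac1{12}.$$
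\end{theorem}

Usually the geometry of random surfaces is deduced from volume asymptotics. We go in the opposite direction, and deduce both theorems from the following one.

\begin{theorem}\label{Local}
Let $\codim Z=o(g)$. Then $\E_ZN(L)=o(g)$ for every fixed $L$. Moreover, for every fixed $R$,
$$\E_Z\frac{\Area\{x\in X:\inj(x)\leq R\}}{\Area(X)}\to0.$$
That is, a $\PP_Z$-random curve converges to $\mathbb H^2$ in the sense of Benjamini-Schramm.
\end{theorem}

Since the sequence is arbitrary, these statements are uniform in $Z$. For instance, given $L$ and $\varepsilon$, there is $\eta>0$ such that $\E_ZN(L)\leq\varepsilon g$ for all large $g$ and \emph{all} subvarieties of codimension at most $\eta g$. Examples of codimension $o(g)$ include the $k$-gonal loci with $k=g/2-o(g)$, and all components of Brill-Noether loci with Brill-Noether number $-o(g)$.

The proof also applies to slowly varying densities on $\M_g$.

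\begin{theorem}\label{Energy}
Let $F=F_g$ be smooth compactly supported real functions on $\M_g$ with $\E_{\M_g}F^2=1$ and $\E_{\M_g}\|\nabla F\|^2=o(g)$. Then the conclusions of Theorem \ref{Local} hold for the measures $F^2\,\PP_{\M_g}$.
\end{theorem}

By approximation, this covers all eigenfunctions of the Friedrichs Weil-Petersson Laplacian with eigenvalue $o(g)$.

\begin{remark}
Our proof uses compactness and gives no rate of convergence. We do not know the largest range of codimensions in Theorem \ref{Local}. The theorem fails for the hyperelliptic locus, of codimension $g-2$, where arcs between nearby Weierstrass points give linearly many closed geodesics of bounded length.
\end{remark}

Mirzakhani's integration formula is not available on $Z$. Instead we use that Stokes' formula holds on $Z$, and that $Z$ is missing only $o(g)$ tangent directions. We apply Stokes' formula three times.
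\begin{itemize}
\item Gradients of length functions show that very short geodesics are rare.
\item Hamiltonian vector fields show that bounded subsurfaces follow their own Weil-Petersson law. Factorial growth of volumes then rules out short handles. A comparison of factorial and exponential growth was used by Budzinski-Louf \cite{BL} to prove planarity of local limits of triangulations.
\item A vector field built from the Hodge norm rules out the remaining planar configurations. Its positivity comes from the formula of Kontsevich \cite{Ko} and Forni \cite{Fo} in the theory of Lyapunov exponents.
\end{itemize}

\textbf{Outlines.} Section 2 contains the basic estimates and reduces Theorem \ref{Local} to two propositions, which are proved in Sections 3 and 4. Theorems \ref{Universal} and \ref{Kappa} are proved in Section 5, and Theorem \ref{Energy} in Section 6. The known results that we use are listed as Facts 1--7 in Appendix A.

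\section{Basic estimates}

Throughout, $g\geq3$, $d=\dim Z$, $j=\codim Z$ and $\E=\E_Z$. Write the hyperbolic metric of $X$ as $\sigma|dz|^2$. We use $|\cdot|$ for pointwise norms on $X$ and $\|\cdot\|$ for $L^2$ norms. The tangent space $T_X$ of $\M_g$ consists of the harmonic Beltrami differentials $\mu=\bar q/\sigma$, with $q$ a holomorphic quadratic differential. The Weil-Petersson length of $\mu$ is $\|\mu\|$, and $J$ is the complex structure.

Local computations take place in Teichm\"uller space, on the smooth part of a branch of $Z$. There we split gradients into tangential and normal parts, $\nabla=\nabla_Z+\nabla^\perp$. We write $\dv_Z\xi$ for the divergence on $Z$ of the tangential part of $\xi$, and $\Delta_Z=\dv_Z\nabla$.

\subsection{Length functions}
The annular cover of a closed geodesic $\gamma$ is the quotient of the upper half plane by $z\mapsto e^{\ell_\gamma}z$. Lift a holomorphic $m$-differential $q$ to it and average over rotations. The result has the form
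$$a_\gamma(q)\,(dz/z)^m,\qquad\text{where}\quad|dz/z|=\sech r$$
and $r$ is the distance to $\gamma$. This defines $a_\gamma(q)$.

\begin{lemma}\label{Bessel}
For every $L$, every $\mu\in T_X$ and all real numbers $x_\gamma$,
$$\sum_{\ell_\gamma\leq L}\frac{d\ell_\gamma(\mu)^2}{\ell_\gamma}\leq C_L\|\mu\|^2,\qquad\Big\|\sum_{\ell_\gamma\leq L}x_\gamma\nabla\ell_\gamma\Big\|^2\leq C_L\sum_{\ell_\gamma\leq L}x_\gamma^2\ell_\gamma .$$
At smooth points of $Z$,
\begin{equation}\label{normal}
\sum_{\ell_\gamma\leq L}\frac{\|\nabla^\perp\ell_\gamma\|^2}{\ell_\gamma}\leq C_L\,j.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu=\bar q/\sigma$. Averaging over rotations does not increase the $L^2$ norm on the band $\{r\leq1\}$ of the annular cover. Hence, by Fact 2 (1),
$$\frac{d\ell_\gamma(\mu)^2}{\ell_\gamma}\leq\ell_\gamma|a_\gamma(q)|^2\leq C\int_{\{r\leq1\}}|\mu|^2\,dA.$$
By Fact 1 (3), these bands together cover each point of $X$ at most $C_L$ times. This gives the first inequality, and the second is its dual. Summing the first over an orthonormal basis of the normal space gives \eqref{normal}.
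\end{proof}

\subsection{Integration by parts}

\begin{lemma}\label{Stokes}
Let $\xi$ be a locally Lipschitz vector field on $\M_g$. Suppose that $\|\xi\|\leq A\sys^{-1/2}$, and that $\dv_Z\xi\geq-A$ almost everywhere on $Z$, where $A$ may depend on $g$. Then $\E\dv_Z\xi\leq0$.
\end{lemma}

\begin{proof}
Choose a smooth projective variety $\widetilde Z$ with a generically finite map onto $\Zb$, which carries the corresponding family of stable curves and on which the boundary has normal crossings. The tangent spaces of $Z$ are complex, so $(\dv_Z\xi)\,\omega^d$ is a constant multiple of $d(\iota_\xi\omega\wedge\omega^{d-1})$ on $Z$. Stokes' formula on $\widetilde Z$ therefore gives $\E\dv_Z\xi=0$ when $\xi$ has compact support.

By Fact 3, $\omega$ has bounded local potentials on $\widetilde Z$, and $1/\sys$ has logarithmic growth along the boundary. The Chern-Levine-Nirenberg inequality \cite[Ch.\ III, \S3]{De} gives $\E(1/\sys)<\infty$.

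Let $0\leq\eta\leq1$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The function $\eta_m=\eta(-\frac1m\log\sys)$ has compact support, and $\|\nabla\eta_m\|\leq\frac Cm\sys^{-1/2}$ by Lemma \ref{Bessel}. Thus
$$\E(\eta_m\dv_Z\xi)=-\E\langle\nabla_Z\eta_m,\xi\rangle\longrightarrow0\qquad(m\to\infty).$$
Fatou's lemma completes the proof.
\end{proof}

\subsection{Estimates for very short geodesics}
Let $\varphi\geq0$ be a smooth function on $(0,\infty)$ that vanishes on $[1,\infty)$. Put
$$u_\varphi=-\sum_{\ell_\gamma\leq1}\int_{\ell_\gamma}^1\frac{\varphi(s)}{s^2}\,ds.$$
Fact 2 (3) gives the first inequality below, and the second is its trace on $Z$:
\begin{equation}\label{psh}
i\partial\bar\partial u_\varphi\geq\sum_\gamma\frac{\varphi'(\ell_\gamma)}{\ell_\gamma^2}\,i\partial\ell_\gamma\wedge\bar\partial\ell_\gamma,\qquad
\Delta_Zu_\varphi\geq\sum_\gamma\frac{\varphi'(\ell_\gamma)}{\ell_\gamma^2}\|\nabla_Z\ell_\gamma\|^2.
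\end{equation}
For $0\leq t\leq1$, define
$$\Lambda_t=g+\sum_{t<\ell_\gamma\leq1}\frac1{\ell_\gamma}.$$

\begin{lemma}\label{Short}
For $0<t\leq1$ we have $\E N(t)\leq C(t^2g+j)$. If $j=o(g)$, then for each fixed $t\in(0,1]$,
\begin{equation}\label{thin}
\limsup\frac{\E N(t)}g\leq Ct,\qquad\limsup\frac{\E\Lambda_t}g\leq C.
\end{equation}
\end{lemma}

\begin{proof}
Since $N(1)\leq3g$, we may assume $t\leq1/4$. Choose $\varphi$ equal to $s^2/t^2$ on $(0,t]$, nondecreasing on $(0,1/2]$, and with $\varphi'\geq-C$. By \eqref{psh} and Lemma \ref{Bessel},
$$\Delta_Zu_\varphi\geq\frac2{t^2}\sum_{\ell_\gamma\leq t}\frac{\|\nabla_Z\ell_\gamma\|^2}{\ell_\gamma}-Cg\geq\frac2{t^2}\Big(\frac2\pi N(t)-Cj\Big)-Cg,$$
where the last step uses Fact 2 (2) and \eqref{normal}. Apply Lemma \ref{Stokes} to the bounded field $\nabla u_\varphi$. The bound for $\Lambda_t$ follows from $\Lambda_t\leq4g+\int_t^1N(s)s^{-2}ds$.
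\end{proof}

\subsection{Estimates for holomorphic differentials}
Let $\Col_c\subset\Col_c^+$ be the collars of the geodesics $c$ with $\ell_c\leq1$, as in Fact 1 (1). For a holomorphic $m$-differential $q$, let $q^0$ be equal to $a_c(q)(dz/z)^m$ on each $\Col_c$, and to zero elsewhere.

\begin{lemma}\label{Sup}
For $m=1,2$,
$$\sum_{\ell_c\leq1}\ell_c|a_c(q)|^2\leq C\|q\|^2,\qquad\sup_X|q-q^0|\leq C\|q\|.$$
\end{lemma}

\begin{proof}
The first bound follows by averaging over rotations on the disjoint annuli $\Col_c^+$. Outside the $\Col_c$, the second is the mean value inequality.

The same inequality, applied inside $\Col_c^+$, gives $|q-q^0|\leq C\|q\|$ on $\partial\Col_c$. Use the flat coordinate $w=x+iy$ on $\Col_c$, with $x\in\mathbb R/\mathbb Z$ and $|y|\leq h$, in which the metric is $\ell_c\cosh r\,|dw|$. Write $q-q^0=f\,dw^m$. The Fourier series of $f$ has no constant term, so $|f|\leq Ce^{-2\pi(h-|y|)}\|q\|$. The function $(\ell_c\cosh r)^{-1}$ is $1$-Lipschitz in $y$, so it is at most $1+h-|y|$. The bound follows.
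\end{proof}

\subsection{Reduction of Theorem \ref{Local}}
An \emph{$L$-handle} of $X$ is an embedded one-holed torus with geodesic boundary of length at most $L$. Let $T(L)$ be the largest number of pairwise disjoint $L$-handles. Let $W_L\subset H_1(X,\mathbb R)$ be the span of the simple closed geodesics of length at most $L$. The next two propositions are proved in Sections 3 and 4.

\begin{proposition}\label{Handles}
If $j=o(g)$, then $\E\,T(L)=o(g)$ for every fixed $L$.
\end{proposition}

\begin{proposition}\label{Homology}
If $j=o(g)$, then $\E\dim W_L=o(g)$ for every fixed $L$.
\end{proposition}

\noindent\textbf{Proof of Theorem \ref{Local}.}
By Fact 1 (2), $N(L)/g$ is bounded. In view of Proposition \ref{Homology}, it suffices to show that $N(L)\geq\varepsilon g$ implies $\dim W_{L'}\geq\varepsilon'g$, where $L'$ and $\varepsilon'>0$ depend only on $L$ and $\varepsilon$.

By Fact 1 (3), each geodesic counted by $N(L)$ crosses at most $C_L$ others. So we can choose $m\geq\varepsilon g/C_L$ disjoint ones. If their span has dimension at least $m/10$, we are done.

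Otherwise they cut $X$ into at least $9m/10$ pieces. At most $2m/3$ pieces have three or more boundary components. So at least $m/5$ pieces have at most two, and these have positive genus. At least $m/10$ of them have genus at most $10g/m$. By Fact 1 (4), each of these contains a geodesic of length at most some $L'$ that does not separate it. Each such geodesic has a dual curve in its own piece, so they are independent in homology. This proves $\E N(L)=o(g)$.

If $\inj(x)\leq R$, the shortest loop at $x$ is homotopic to a simple closed geodesic $\gamma$ with $\ell_\gamma\leq2R$. Then $x$ lifts to the region $\{\sinh(\ell_\gamma/2)\cosh r\leq\sinh R\}$ of the annular cover, which has area at most $4\sinh R$. Hence $\Area\{\inj\leq R\}\leq4N(2R)\sinh R$. \qed

\section{Estimates for short handles}

\subsection{The law of a subsurface}
Fix $k\geq2$. Let $\mathcal T$ be the Teichm\"uller space of the surface $S_{k,1}$ of genus $k$ with one geodesic boundary, whose length $b>0$ is allowed to vary. Its quotient by the mapping class group is $\mathcal N=\bigcup_{b>0}\M_{k,1}(b)$. Define a measure on $\mathcal N$ by
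$$I_g(f)=\frac1g\,\E\sum_{Y\subset X}f(Y),$$
where $Y$ runs over the embedded subsurfaces of type $S_{k,1}$ with geodesic boundary. By Fact 1 (2), $I_g\{b\leq B\}\leq2e^{B+7}$. So every subsequence of $I_g$ has a vague limit point $I$, and
\begin{equation}\label{mass}
I\{b\leq B\}\leq2e^{B+8}.
\end{equation}

\begin{lemma}\label{Gibbs}
If $j=o(g)$, then the conditional measures of $I$ on the spaces $\M_{k,1}(b)$ are the Weil-Petersson probability measures.
\end{lemma}

\begin{proof}
Lift $I_g$ to $\mathcal T$ by $\widetilde I_g(f)=\frac1g\E\sum_\iota f_\iota$. Here $\iota$ runs over the isotopy classes of orientation preserving embeddings $S_{k,1}\to X$, and $f_\iota(X)=f(\iota^*X)$. Lift $I$ in the same way. Let $b,\ell_i,\tau_i$ be Fenchel-Nielsen coordinates on $\mathcal T$. It suffices to prove
\begin{equation}\label{inv}
\widetilde I(\partial f/\partial\tau_i)=\widetilde I(\partial f/\partial\ell_i)=0\qquad\text{for all }f\in C_c^\infty(\mathcal T),
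\end{equation}
since then $\widetilde I$ is the product of a measure in $b$ with $\prod d\ell_i\,d\tau_i$.

Let $u$ be one of the $\ell_i,\tau_i$, and let $u^*$ be the conjugate coordinate. Consider the smooth vector field
\begin{equation}\label{ham}
\xi=\sum_\iota f_\iota\,J\nabla u_\iota .
\end{equation}
Hamiltonian fields on $Z$ have zero divergence. Hence
$$\dv_Z\xi=\sum_\iota\langle\nabla f_\iota,J\nabla u_\iota\rangle-\sum_\iota\langle\nabla^\perp f_\iota,J\nabla^\perp u_\iota\rangle .$$
The coordinates of a subsurface extend to Fenchel-Nielsen coordinates of $X$. By Wolpert's formula for $\omega$, the first sum is a fixed nonzero multiple of $\sum_\iota(\partial f/\partial u^*)_\iota$.

To bound the second sum, choose finitely many simple closed curves $c$ in $S_{k,1}$ whose lengths immerse $\mathcal T$. One may take the boundary, the pants curves, and for each pants curve two curves that cross only it and differ by a Dehn twist. On the support of $f$, both $df$ and $du$ are combinations of the $d\ell_c$ with bounded coefficients, and all $\ell_c$ are at most some $L$.

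A given geodesic of $X$ equals $\iota(c)$ for at most $C_f$ embeddings with $\iota^*X\in\operatorname{supp}f$. Indeed, these subsurfaces have bounded diameter and boundary length, so there are boundedly many by Fact 1 (3). Each has boundedly many markings in $\operatorname{supp}f$. By \eqref{normal}, the second sum is therefore at most
$$C_f\sum_{\ell_\gamma\leq L}\|\nabla^\perp\ell_\gamma\|^2\leq C_f\,j$$
in absolute value. In the same way, Lemma \ref{Bessel} gives
\begin{equation}\label{hamnorm}
\|\xi\|^2\leq C_f\,g.
\end{equation}
Lemma \ref{Stokes}, applied to $\pm\xi$, now gives $|\widetilde I_g(\partial f/\partial u^*)|\leq C_f\,j/g$. This proves \eqref{inv}.
\end{proof}

\subsection{Joining the handles}

\begin{lemma}\label{Walks}
Let $0<t\leq1/2$. There is a family of at most $N(t)+1$ piecewise geodesic paths on $X$, of total length at most $C\Lambda_t$, that meets every handle and avoids every closed geodesic of length at most $t$.
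\end{lemma}

\begin{proof}
Let $X_0$ be the complement of the interiors of the collars $\Col_c$. Choose a maximal $\frac1{10}$-separated set in $X_0$, and join its points by segments whenever their distance is at most $\frac3{10}$. These segments have total length at most $Cg$. The injectivity radius along them exceeds $1/4$, so they avoid the geodesics of length at most $t$.

For each $c$ with $t<\ell_c\leq1$, add a path of length at most $C/\ell_c$ that joins two chosen points across $\Col_c$. The resulting graph has at most $N(t)+1$ components. Traverse each component by a path that uses every edge twice.

Every handle contains an ideal triangle, and hence an embedded disc of radius $\frac12\log3>\frac12$. The center of this disc lies in $X_0$, so the disc contains a vertex of the graph.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{Handles}.}
Suppose that $\E\,T(L)\geq\varepsilon g$ along a subsequence, where $L\geq1$. We choose constants in the following order: first $A$, depending only on $\varepsilon$; then a large integer $k$; then a small $t\leq e^{-L}$. Put $B=k(L+2A)+1$. Let $K\subset\mathcal N$ be the set of surfaces that have $t\leq b\leq B$, have no closed geodesic shorter than $t$, and contain $k$ disjoint $L$-handles. This set is compact.

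\smallskip
\noindent$\bullet$ \textbf{Lower bound for $I(K)$.}
Take $T(L)$ disjoint $L$-handles in $X$. By Fact 1 (1), no geodesic of length at most $t$ crosses their boundaries. Discard the handles that contain such a geodesic, possibly as their boundary; there are at most $N(t)$ of them.

For each remaining handle, mark one visit by one of the paths of Lemma \ref{Walks}. Along each path, divide the marks into consecutive blocks of $k$, leaving fewer than $k$ over. Discard the blocks that span a subpath longer than $Ak$; there are at most $C\Lambda_t/(Ak)$ of them.

Fix a remaining block. The union of its subpath and its $k$ handles is connected. Collapse each of these handles to a point, choose a spanning tree of the resulting graph, and let $Y_0$ be its preimage. A thin neighborhood of $Y_0$ has type $S_{k,1}$ and boundary length at most $B$. It is isotopic to a subsurface $Y$ with geodesic boundary of length at most $B$, and $Y$ contains the $k$ handles. Different blocks give different $Y$, since $Y$ cannot contain more than $k$ disjoint handles.

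The geodesics of length at most $t$ avoid $Y_0$, so none lies in the interior of $Y$. Thus $Y\in K$, except for at most $2N(t)$ subsurfaces whose boundary is shorter than $t$. We obtain
$$\#\{Y\subset X:Y\in K\}\geq\frac1k\Big(T(L)-\frac{C\Lambda_t}A\Big)-4N(t)-1.$$
Take expectations and use \eqref{thin}. If $A$ is a large multiple of $1/\varepsilon$, and $t$ is small in terms of $k$ and $\varepsilon$, then $\liminf I_g(K)\geq\varepsilon/(2k)$. Since $K$ is compact, every vague limit point satisfies
\begin{equation}\label{lower}
I(K)\geq\frac\varepsilon{2k}.
\end{equation}

\noindent$\bullet$ \textbf{Upper bound for $I(K)$.}
Let $b\leq B$. By Mirzakhani's integration formula \cite{Mi07a} on $\M_{k,1}(b)$, the Weil-Petersson probability of containing $k$ disjoint $L$-handles is at most
$$\frac{C^k}{k!\,V_{k,1}(b)}\int_{[0,L]^k}V_{0,k+1}(b,x_1,\dots,x_k)\prod_{i=1}^kx_iV_{1,1}(x_i)\,dx_i .$$
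By Fact 5, this is at most $C_L^ke^{B/2}/(2k)!$. Lemma \ref{Gibbs} and \eqref{mass} give
$$I(K)\leq\frac{C_{L,\varepsilon}^k}{(2k)!},$$
with a constant independent of $k$ and $t$. For large $k$ this contradicts \eqref{lower}. \qed

\section{Estimates for the homology of short geodesics}

Let $S_L=W_L\cap W_L^\perp$ be the radical of the intersection form on $W_L$. The rank of this form is $\rk(L)=\dim W_L-\dim S_L$, which is nondecreasing in $L$. We first bound the rank by the number of handles, and then bound the radical by Stokes' formula.

\begin{lemma}\label{Rank}
We have $\rk(L)\leq C_L\,T(4L)$.
\end{lemma}

\begin{proof}
Fix $T(4L)$ disjoint $4L$-handles. Suppose that two geodesics of length at most $L$ avoid them and have nonzero algebraic intersection. Choose a spanning tree in their union. Two of the fundamental cycles have nonzero intersection number, so the tree together with the two corresponding edges has a one-holed torus as regular neighborhood. This gives a further disjoint $4L$-handle, which is impossible.

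Hence the geodesics that avoid the handles span an isotropic subspace of $W_L$. A geodesic that meets a given handle either lies in it or crosses its boundary. By Fact 1 (3), those of length at most $L$ span a space of dimension at most $C_L$. So $W_L$ has an isotropic subspace of codimension at most $C_LT(4L)$, and the rank is at most twice this number.
\end{proof}

\subsection{Covolumes of isotropic subspaces}
Identify homology with cohomology. For $v\in H^1(X,\mathbb R)$, let $\alpha_v$ be the holomorphic $1$-form whose real part represents $v$. The Hodge norm is $\|v\|=\|\alpha_v\|$. For an isotropic subspace $S$ with a fixed basis $w_1,\dots,w_s$, define a function on Teichm\"uller space by
$$\Phi_S=\log\|w_1\wedge\dots\wedge w_s\|^2.$$
Its derivatives do not depend on the basis, and are given in Fact 6. In particular, $\Delta_Z\Phi_S\geq0$.

\begin{lemma}\label{Positive}
For every isotropic $S$ and $0<t\leq1$,
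$$\Delta_Z\Phi_S\geq\frac{(\dim S-N(t))_+^2}{\pi g}-\frac{Cj}t.$$
\end{lemma}

\begin{proof}
In the complex span of $\{\alpha_v:v\in S\}$, consider the forms with zero periods on all geodesics of length at most $t$. Let $\beta_1,\dots,\beta_e$ be an orthonormal basis of this subspace, so that $e\geq\dim S-N(t)$. Put $b=\sum|\beta_i|^2$. The value $b(x)$ is the maximum of $|\beta(x)|^2$ over unit vectors of the subspace. Since $\ell_c|a_c(\beta)|=|\int_c\beta|$, Lemma \ref{Sup} gives $b\leq C/t$.

By Fact 6, $\partial\bar\partial\Phi_S$ dominates the Hermitian form
$$Q(\mu)=\sum_{i,l\leq e}\Big|\int_X\mu\beta_i\beta_l\Big|^2.$$
Its trace on $T_X$ is
$$\sum_{i,l}\|\beta_i\beta_l\|^2=\int_Xb^2\,dA\geq\frac{e^2}{4\pi g}.$$
Bessel's inequality in the index $l$ gives $Q(\mu)\leq\int_X|\mu|^2b\,dA\leq\frac Ct\|\mu\|^2$. So restricting to the tangent space of $Z$ lowers the trace by at most $Cj/t$. Finally, $\Delta_Z$ is four times the trace of $\partial\bar\partial$ on that space.
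\end{proof}

\subsection{Averaging over scales}
The subspace $S_L(X)$ jumps as $X$ moves. We smooth out the jumps by averaging over many values of $L$. Fix $L_-\geq1$ and $M\geq1$, and put $L_+=e^ML_-$. Let $\chi$ be a smooth probability density supported in $(\log L_-,\log L_+)$, with $\chi\leq2/M$. Define a vector field on $\M_g$ by
\begin{equation}\label{field}
\xi(X)=\int_0^\infty\chi(\log L)\,(\nabla\Phi_S)(X)\Big|_{S=S_L(X)}\,\frac{dL}L .
\end{equation}

\begin{lemma}\label{Div}
The field $\xi$ is locally Lipschitz. With $t=e^{-L_+}$, we have almost everywhere on $Z$
$$\dv_Z\xi\geq\int_0^\infty\chi(\log L)\,\Delta_Z\Phi_{S_L}\,\frac{dL}L-\frac CM\Lambda_t-C_{L_+}\big(\rk(L_+)+j\big).$$
\end{lemma}

\begin{proof}
List the simple closed geodesics by increasing length, breaking ties arbitrarily. Keep those whose class is not in the span of the earlier ones. This gives $\gamma_1,\dots,\gamma_{2g}$, with lengths $\ell_1\leq\dots\leq\ell_{2g}$. Let $S^i$ be the radical of the span of $\gamma_1,\dots,\gamma_i$, and $S^0=0$.

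There are two kinds of steps. If $\gamma_i$ pairs trivially with $S^{i-1}$, then $S^i\supset S^{i-1}$ with codimension one. Otherwise $S^i=S^{i-1}\cap\gamma_i^\perp$, and we call $i$ a \emph{descent}. There are exactly $\rk(L_+)/2$ descents with $\ell_i\leq L_+$.

In both cases, let $v_i$ be a unit vector in the larger of $S^{i-1},S^i$ that is Hodge orthogonal to the smaller, and put $\alpha_i=\alpha_{v_i}$. By Fact 6,
$$\zeta_i:=\nabla\Phi_{S^i}-\nabla\Phi_{S^{i-1}}=\pm2\bar\alpha_i^2/\sigma .$$
Since $\nabla\Phi_{S_L}=\sum_{\ell_i\leq L}\zeta_i$, we have
\begin{equation}\label{piece}
\xi=\sum_i\zeta_i\int_{\log\ell_i}^\infty\chi .
\end{equation}

On a small ball in Teichm\"uller space, only finitely many curves ever have length at most $L_+$. Each ordering of their lengths defines a closed subset of the ball. On this subset $\xi$ agrees with the smooth field \eqref{piece}, in which the $\gamma_i$ are held fixed. Hence $\xi$ is continuous and locally Lipschitz. At almost every point of $Z$ in such a subset, the derivatives of the two fields along $Z$ agree. Therefore
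\begin{equation}\label{divformula}
\dv_Z\xi=\int_0^\infty\chi(\log L)\,\Delta_Z\Phi_{S_L}\frac{dL}L-\sum_i\chi(\log\ell_i)\,\langle\nabla_Z\log\ell_i,\zeta_i\rangle .
\end{equation}

Only the indices with $1<\ell_i<L_+$ contribute to the last sum. For these, Fact 2 (1) gives
\begin{equation}\label{jump}
\begin{aligned}
|\langle\nabla_Z\log\ell_i,\zeta_i\rangle|&\leq\sup_X|\zeta_i|+\|\nabla^\perp\ell_i\|\,\|\zeta_i\|\\
&\leq3\sup_X|\alpha_i|^2+\|\nabla^\perp\ell_i\|^2,
\end{aligned}
\end{equation}
where we used $\|\zeta_i\|\leq2\sup|\alpha_i|$. By \eqref{normal}, the normal terms add up to at most $C_{L_+}j$.

It remains to bound $\sum\sup|\alpha_i|^2$. Let $\ell_c\leq t$. No geodesic of length at most $L_+$ crosses $c$, so the class of $c$ lies in both $S^{i-1}$ and $S^i$. Hence $v_i$ is orthogonal to it for the intersection form and for the Hodge product. This means that $\int_c\alpha_i=0$. Lemma \ref{Sup} then gives $\sup|\alpha_i|^2\leq C\,\mathcal Q(v_i)$, where
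$$\mathcal Q(v)=\|v\|^2+\sum_{t<\ell_c\leq1}|a_c(\alpha_v)|^2.$$
By the same lemma, the quadratic form $\mathcal Q$ has trace at most $C\Lambda_t$ and norm at most $C/t$. The trace of $\mathcal Q$ on $S^i$ falls by $\mathcal Q(v_i)$ at a descent, and rises by $\mathcal Q(v_i)$ at any other step. So
$$\sum_{\ell_i\leq L_+}\mathcal Q(v_i)=\tr(\mathcal Q|_{S_{L_+}})+2\sum_{\substack{\ell_i\leq L_+\\ i\text{ a descent}}}\mathcal Q(v_i)\leq C\Lambda_t+\frac Ct\rk(L_+).$$
Substitute this and \eqref{jump} into \eqref{divformula}, and use $\chi\leq2/M$.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{Homology}.}
Suppose that $\E\dim W_{L_-}\geq\varepsilon g$ along a subsequence, for some $L_-\geq1$. By \eqref{thin}, choose $t_0$ with $\limsup\E N(t_0)/g\leq\varepsilon/2$. Fix $M$, and let $\xi$ be the field \eqref{field}. Proposition \ref{Handles} and Lemma \ref{Rank} give $\E\rk(L_+)=o(g)$.

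For $L_-\leq L\leq L_+$ we have $\dim S_L\geq\dim W_{L_-}-\rk(L_+)$. Lemma \ref{Positive} with $t=t_0$ and Jensen's inequality give, uniformly in this range,
$$\E\,\Delta_Z\Phi_{S_L}\geq\frac{\varepsilon^2}{4\pi}g-o(g).$$
By Lemma \ref{Div} and \eqref{thin},
\begin{equation}\label{final}
\E\dv_Z\xi\geq\Big(\frac{\varepsilon^2}{4\pi}-\frac CM-o(1)\Big)g,
\end{equation}
where $C$ is independent of $M$.

On the other hand, Fact 6 and Lemma \ref{Sup} give $\|\xi\|\leq Cg(1+\sys^{-1/2})$. Lemma \ref{Div} shows that $\dv_Z\xi$ is bounded below for each $g$. So $\E\dv_Z\xi\leq0$ by Lemma \ref{Stokes}. This contradicts \eqref{final} when $M$ is large. \qed

\section{Proof of Theorem \ref{Universal} and Theorem \ref{Kappa}}

\subsection{A local formula for $\kappa$ classes}
Let $\Delta\leq0$ be the Laplacian of $X$, and put $G=2(2-\Delta)^{-1}$. This operator is symmetric, preserves positivity, and satisfies $G1=1$. For $x\in X$, define a positive operator $\Psi_x$ on the Hermitian space $T_X$ by
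$$\langle\Psi_x\mu,\mu\rangle=G(|\mu|^2)(x),\qquad\text{so that}\qquad\int_X\Psi_x\,dA=\mathrm{Id}.$$
Let $P$ be the orthogonal projection onto the tangent space of $Z$, and put $H_x=P\Psi_xP$. Facts 4 and 7 give
\begin{equation}\label{local}
\langle\kappa_{a_1}\cdots\kappa_{a_m}\rangle_Z=\prod_{i=1}^m\frac{a_i+1}{(2\pi)^{a_i+1}}\cdot\E\int_{X^m}\mathcal D\big(H_{x_1}^{[a_1]},\dots,H_{x_m}^{[a_m]}\big)\,dA^m.
\end{equation}
Here $\mathcal D$ is the multilinear function of Fact 7, and $H^{[a]}$ means that $H$ is repeated $a$ times.

Let $w=\ell_c^{-1}\sech^2r$ on each $\Col_c^+$, and $w=0$ elsewhere. Then $\int_Xw\,dA\leq\pi N(1)$.

\begin{lemma}\label{Dom}
The integrand in \eqref{local} lies between $0$ and $\prod_iC^{a_i}(1+w(x_i))$. Consequently, for every subvariety $Z$,
\begin{equation}\label{growth}
0\leq\langle\kappa_{a_1}\cdots\kappa_{a_m}\rangle_Z\leq g^m\,C^{m+a_1+\dots+a_m}.
\end{equation}
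\end{lemma}

\begin{proof}
Let $\mu=\bar q/\sigma$, so that $|\mu|^2\leq2|q-q^0|^2+2|q^0|^2$. By Lemma \ref{Sup}, the form $G(|q-q^0|^2)(x)$ is an average of rank one forms of norm at most $C$. So its trace is at most $C$.

On a collar we have $(2-\Delta)\sech^2r=4\sech^4r$. Let $\eta_c$ be a fixed smooth cutoff function of $\ell_c\cosh r$, equal to $1$ on $\Col_c$ and supported in $\Col_c^+$. Since $\sech r\leq\ell_c$ outside $\Col_c$,
$$(2-\Delta)(\eta_c\sech^2r)\geq4\cdot\mathbf 1_{\Col_c}\sech^4r-C\ell_c^2\,\mathbf 1_{\Col_c^+}.$$
Applying $G$ gives
$$G(|q^0|^2)(x)\leq\frac12\sum_c|a_c(q)|^2(\eta_c\sech^2r)(x)+C\sum_c\ell_c^2|a_c(q)|^2\,G(\mathbf 1_{\Col_c^+})(x).$$
The form $|a_c(q)|^2$ has rank at most one and trace at most $C/\ell_c$. So the second sum has trace at most $C$. The first sum has at most one nonzero term.

Thus $\Psi_x$ is bounded by the sum of a positive operator of trace at most $C$ and one of rank at most one and trace at most $Cw(x)$. The same holds for $H_x$. The lemma now follows from Fact 7 and $N(1)\leq3g$.
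\end{proof}

\begin{lemma}\label{Traces}
There are universal constants $\theta_1,\theta_2,\dots$ with the following property. Let $j=o(g)$, let $X$ have law $\PP_Z$, and let $x,y$ be independent uniform points of $X$. Then, in probability,
$$\tr H_x^k\to\theta_k,\qquad\tr(H_xH_y)\to0.$$
\end{lemma}

\begin{proof}
The identity $\int\Psi_x\,dA=\mathrm{Id}$ shows that the means of $\tr\Psi_x$, $\tr((1-P)\Psi_x)$ and $\tr(H_xH_y)$ are
$$\frac3{4\pi},\qquad\frac j{\Area(X)},\qquad\frac d{\Area(X)^2}.$$
All three variables are nonnegative, so the second assertion follows. In the trace norm,
$$\|\Psi_x-H_x\|_1\leq2\big(\tr\Psi_x\cdot\tr((1-P)\Psi_x)\big)^{1/2}\to0$$
in probability. It remains to treat $\tr\Psi_x^k$.

On $\mathbb H^2$, the operator $G$ has a positive radial kernel of integral one. Let $\Psi_x^R$ be obtained by truncating this kernel at distance $R$, and let $\epsilon(R)$ be the mass removed. Then $\Psi_x-\Psi_x^R\geq0$, and its integral over $X$ is $\epsilon(R)\,\mathrm{Id}$. So its trace has mean $3\epsilon(R)/4\pi$, which tends to zero as $R\to\infty$.

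The trace of $(\Psi_x^R)^k$ is an integral, over the $k$-th power of the ball of radius $R$ about a lift of $x$, of a cyclic product of Bergman kernels for quadratic differentials. The Bergman kernel of $X$ is the Poincar\'e series of the kernel of $\mathbb H^2$, which has norm $\frac3{4\pi}\sech^4(r/2)$ at distance $r$. When $\inj(x)\geq1$, at most $Ce^r$ orbit points lie within distance $r$. So the nonidentity terms tend to zero uniformly on the ball as $\inj(x)\to\infty$.

By Theorem \ref{Local}, $\tr(\Psi_x^R)^k$ therefore converges in probability to the corresponding trace on $\mathbb H^2$. These traces increase with $R$ and are at most $(3/4\pi)^k$. Let $\theta_k$ be their limit.
\end{proof}

\subsection{Passing to the limit}\

\noindent\textbf{Proof of Theorem \ref{Kappa}.}
Expand the integrand of \eqref{local} into traces by Fact 7. A trace that involves two different points contains a factor $H_x^{1/2}H_y^{1/2}$, whose squared Hilbert-Schmidt norm is $\tr(H_xH_y)$. By Lemma \ref{Traces}, such traces tend to zero in probability. So the integrand converges in probability to a product of $m$ universal constants, the $i$-th depending only on $a_i$.

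The average of $w$ over $X$ is bounded, and its expectation tends to zero by Theorem \ref{Local}. Lemma \ref{Dom} therefore gives uniform integrability. Hence there are universal constants $s_a'$ with
$$(2g)^{-m}\langle\kappa_{a_1}\cdots\kappa_{a_m}\rangle_Z\to s'_{a_1}\cdots s'_{a_m}.$$
On $\Mb_{g,1}$ we have $\kappa_1=p_1^*\kappa_1+\psi_1$. It follows that
\begin{equation}\label{onepoint}
\frac{V_{Z,1}(L)}{V_Z}=\sum_{a\geq0}\langle\kappa_a\rangle_Z\frac{u^{a+1}}{(a+1)!},\qquad u=2\pi^2+\frac{L^2}2.
\end{equation}
By \eqref{growth}, we may divide by $2g$ and take the limit term by term. For $Z=\M_g$, comparison with \eqref{Mir} and \eqref{sa} gives $s_a'=s_a$.

For the second limit, let $\delta$ be the total boundary class. Mumford's relation is $12\lambda_1=\kappa_1+\delta$, and $\langle\kappa_1\rangle_Z=d/2\pi^2$. So it suffices to show that $\langle\delta\rangle_Z=o(g)$.

Take $\varphi=1$ on $(0,1/2]$ in \eqref{psh}, and write $dd^c=\frac i\pi\partial\bar\partial$. Then $dd^cu_\varphi\geq-\Upsilon$ on $\M_g$, where
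$$\Upsilon=C\sum_{1/2\leq\ell_\gamma\leq1}i\partial\ell_\gamma\wedge\bar\partial\ell_\gamma\leq C\omega$$
by Lemma \ref{Bessel}. By Fact 3, $u_\varphi=\frac1{2\pi^2}\sum\log|z_i|+O(1)$ near the boundary. Thus $dd^cu_\varphi+C\omega$ extends to a closed positive current on $\widetilde Z$ in the class $C[\omega]$, and this current dominates $\delta/2\pi^2$.

Since $\omega$ has bounded local potentials, we may multiply this current by $\omega^{d-1}$, and the total mass is cohomological \cite[Ch.\ III, \S3]{De}. Also, $\omega^d$ puts no mass on the boundary. Separating the boundary from the interior gives
$$\frac1{2\pi^2}\int_{\Zb}\delta\,\omega^{d-1}\leq-\int_Zdd^cu_\varphi\wedge\omega^{d-1}\leq\int_Z\Upsilon\wedge\omega^{d-1}.$$
The trace of $\Upsilon$ is at most $CN(1)$. Hence $0\leq\langle\delta\rangle_Z\leq C\,\E N(1)=o(g)$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{Universal}.}
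Assume (1). For an entire function $f=\sum f_az^a$, put $\kappa[f]=\sum f_a\kappa_a$ and $f^\flat=(f-f(0))/z$. Let $p:\Mb_{g,n}\to\Mb_{g,n-1}$ forget the last point, and let $D_i$ be the image of its $i$-th section. The standard comparison formulae \cite{AC} read
\begin{gather*}
\kappa[f]=p^*\kappa[f]+f(\psi_n),\qquad p_*f(\psi_n)=\kappa[f^\flat],\\
f(\psi_i)=p^*f(\psi_i)+D_i\,p^*f^\flat(\psi_i),\qquad\psi_nD_i=0,\qquad D_iD_{i'}=0\quad(i\neq i').
\end{gather*}
They show that the push-forward of a class
$$e^{2\pi^2\kappa_1}\prod_l\kappa[h_l]\prod_{i\leq n}f_i(\psi_i)$$
is a finite linear combination of classes of the same form, with coefficients and entire functions independent of $g$. Exactly one term has more $\kappa$ factors than before. It is obtained by replacing $f_n(\psi_n)$ with $\kappa[(e^{2\pi^2z}f_n)^\flat]$.

Apply this $n$ times to \eqref{VZ}, and put $u_i=2\pi^2+L_i^2/2$. By \eqref{growth}, for fixed $L_1,\dots,L_n\in\mathbb C$,
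$$\frac{V_{Z,n}(L_1,\dots,L_n)}{V_Z}=\Big\langle\prod_{i=1}^n\sum_{a\geq0}\kappa_a\frac{u_i^{a+1}}{(a+1)!}\Big\rangle_Z+O(g^{n-1}).$$
Theorem \ref{Kappa}, \eqref{growth} and \eqref{sa} give the limit in (2) at every point of $\mathbb C^n$. The polynomials $V_{Z,n}$ have nonnegative coefficients, since $\kappa_1$ and the $\psi_i$ are nef. So the normalized polynomials are locally bounded, and the convergence is locally uniform by Vitali's theorem.

Conversely, assume (2) for $n=1$. Compare the coefficients of $u^2$ in \eqref{onepoint} and \eqref{sa}. We get $\langle\kappa_1\rangle_Z/2g\to3/4\pi^2$, which says that $d/3g\to1$. \qed

\section{Asymptotics for slowly varying densities}

\noindent\textbf{Proof of Theorem \ref{Energy}.}
Now $Z=\M_g$ and $j=0$. Let $\E_F$ be the expectation for $F^2\,\PP_{\M_g}$. For every locally Lipschitz vector field $\xi$, integration by parts gives
\begin{equation}\label{weighted}
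|\E_F\dv\xi|=2\,|\E_{\M_g}F\langle\nabla F,\xi\rangle|\leq o(\sqrt g)\,\big(\E_F\|\xi\|^2\big)^{1/2}.
\end{equation}
The proof of Theorem \ref{Local} used the measure only through \eqref{thin}, and through the bound $\E\dv_Z\xi\leq0$ for the field \eqref{field} and for plus and minus the field \eqref{ham}. In both places the weaker bound $o(g)$ suffices. By \eqref{weighted}, it is enough to prove \eqref{thin} for $\E_F$, and to show that $\E_F\|\xi\|^2/g$ is bounded for these fields.

Choose $\varphi(s)=s$ on $(0,1/2]$ in \eqref{psh}. Fact 2 (2) and Lemma \ref{Bessel} give
$$\Delta_Zu_\varphi\geq\frac2\pi\Lambda_0-Cg,\qquad\|\nabla u_\varphi\|^2\leq C\Lambda_0.$$
The expectation $\E_F\Lambda_0$ is finite, because $F$ has compact support. So \eqref{weighted} implies $\E_F\Lambda_0\leq Cg$ for large $g$. This proves \eqref{thin}, since $N(t)\leq t\Lambda_0$ and $\Lambda_t\leq\Lambda_0$.

For the field \eqref{ham}, the required bound is \eqref{hamnorm}. For the field \eqref{field}, let $b=\sum|\beta_i|^2$, where $\beta_1,\dots,\beta_g$ is an orthonormal basis of holomorphic $1$-forms. Lemma \ref{Sup} gives $b\leq C(1+w)$. By Fact 6, for every isotropic $S$,
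$$\|\nabla\Phi_S\|^2\leq4\int_Xb^2\,dA\leq C\Lambda_0.$$
Hence $\E_F\|\xi\|^2\leq Cg$. \qed

\appendix
\section{Some standard facts}

\noindent\textbf{Fact 1.} Let $X$ be a closed hyperbolic surface of genus $g$.

(1) \cite[\S4.1]{Bu} The simple closed geodesics $c$ with $\ell_c\leq1$ are disjoint. Let $r$ be the distance to $c$, and put
$$\Col_c=\{\ell_c\cosh r\leq1\},\qquad\Col_c^+=\{\ell_c\cosh r<2\}.$$
The $\Col_c^+$ are disjoint embedded annuli. We have $\inj\leq1/2$ on each $\Col_c$, and $\sinh(\inj)\geq1/2$ outside their interiors. If $\ell_c\leq e^{-L}$, no closed geodesic of length at most $L$ crosses $c$.

(2) \cite[Lemma 6.6.4]{Bu} For all $L$, we have $N(L)\leq ge^{L+7}$.

(3) A ball of radius $R$ in the universal cover meets at most $C_{L,R}$ lifts of simple closed geodesics of length at most $L$. Indeed, the corresponding deck transformations move the center by at most $L+2R$. If the injectivity radius at the center is small enough in terms of $L$ and $R$, they all stabilize one lifted collar, so there is only one lift. Otherwise their number is bounded by an area count.

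(4) \cite{Pa} A compact hyperbolic surface $Y$ with geodesic boundary has a pants decomposition whose curves have length at most $\max\{\ell(\partial Y),\Area(Y)\}$.

\medskip
\noindent\textbf{Fact 2.} \cite[\S1.2, \S2.3]{Wo08} Let $\gamma$ be a simple closed geodesic and $\mu=\bar q/\sigma$.

(1) (Gardiner) $d\ell_\gamma(\mu)=\ell_\gamma\operatorname{Re}a_\gamma(q)$. In particular, $|d\log\ell_\gamma(\mu)|\leq\sup_X|\mu|$.

(2) (Riera) $\|\nabla\ell_\gamma\|^2\geq\frac2\pi\ell_\gamma$.

(3) (Wolpert) $\ell_\gamma\,i\partial\bar\partial\ell_\gamma\geq2i\,\partial\ell_\gamma\wedge\bar\partial\ell_\gamma$.

\medskip
\noindent\textbf{Fact 3.} \cite{Wo85,Wo90} The form $\omega$ extends to $\Mb_g$ as a closed positive current with continuous local potentials, in the class $2\pi^2\kappa_1$. If $z_i$ is the smoothing parameter of a node and $\ell_i$ is the length of the corresponding geodesic, then locally $2\pi^2/\ell_i=-\log|z_i|+O(1)$.

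\medskip
\noindent\textbf{Fact 4.} For a Hermitian operator $H$ on $T_X$, let $\omega_H$ be the associated $(1,1)$-form, normalized by $\omega_{\mathrm{Id}}=\omega$. By \cite{Wo86}, the hyperbolic metric on the relative canonical bundle has Chern form $\frac1{2\pi}(dA+\omega_{\Psi_x})$, in the splitting given by harmonic lifts. Hence $\kappa_a$ is represented on $\M_g$ by
$$\frac{a+1}{(2\pi)^{a+1}}\int_X\omega_{\Psi_x}^a\,dA.$$
This metric is good in the sense of Mumford \cite{Wo90}. Apply \cite[Theorem 1.4]{Mu} on resolutions of the fiber powers of the universal curve over $\widetilde Z$. It follows that integrals over $Z$ of products of these forms equal the corresponding intersection numbers on $\Zb$.

\medskip
\noindent\textbf{Fact 5.} \cite{Mi13,MaZ,MZ} For $x_i\geq0$ we have
$$V_{h,n}\leq V_{h,n}(x_1,\dots,x_n)\leq e^{(x_1+\dots+x_n)/2}V_{h,n}.$$
For $k\geq2$ we have $V_{0,k+1}\leq C^kk!$ and $V_{k,1}\geq C^{-k}(2k)!$.

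\medskip
\noindent\textbf{Fact 6.} \cite{Ko,Fo} Let $v_1,\dots,v_s$ be a Hodge orthonormal basis of an isotropic subspace $S$. Then the forms $\alpha_i=\alpha_{v_i}$ are orthonormal over $\mathbb C$, and with a universal sign,
$$\nabla\Phi_S=\pm\frac2\sigma\sum_{i\leq s}\bar\alpha_i^2,\qquad\partial\bar\partial\Phi_S(\mu,\bar\mu)\geq\sum_{i,l\leq s}\Big|\int_X\mu\alpha_i\alpha_l\Big|^2.$$
To check this, extend the $v_i$ to the $A$-cycles of a real symplectic basis in which the period matrix $\Omega$ equals $\sqrt{-1}\,\mathrm{Id}$ at $X$. Then $\Phi_S=\log\det\operatorname{Im}\Omega''-\log\det\operatorname{Im}\Omega$, where $\Omega''$ is the lower right block of size $g-s$. Along a holomorphic curve, its Levi form at $X$ is $\frac14(\|\dot\Omega\|^2-\|\dot\Omega''\|^2)$, in Hilbert-Schmidt norms. Both formulae now follow from Rauch's formula $\dot\Omega_{il}=\pm2\sqrt{-1}\int_X\mu\alpha_i\alpha_l$.

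\medskip
\noindent\textbf{Fact 7.} For Hermitian operators $H_1,\dots,H_a$ on a space of dimension $d$, put
$$\mathcal D(H_1,\dots,H_a)=\sum_{\rho\in\mathfrak S_a}\operatorname{sgn}(\rho)\prod_{(i_1\dots i_k)\text{ a cycle of }\rho}\tr(H_{i_1}\cdots H_{i_k}).$$
Then the top degree part of $\omega_{H_1}\wedge\dots\wedge\omega_{H_a}\wedge e^\omega$ is $\mathcal D(H_1,\dots,H_a)\,\omega^d/d!$. For positive operators, $\mathcal D$ is nonnegative, monotone in each argument, and at most $\prod\tr H_i$. It vanishes if an operator of rank one is repeated. By multilinearity, these statements reduce to the case $H_i=e_ie_i^*$, where $\mathcal D$ is the Gram determinant of the vectors $e_i$.

\end{document}
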